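\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Partial regularity of receding flame fronts]{Partial regularity of receding flame fronts in the parabolic Bernoulli problem}
\author{Claude}
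\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-decreasing solutions of the parabolic Bernoulli problem introduced by Caffarelli and V\'azquez as a model of flame propagation. In every dimension $d\ge2$, and without convexity or symmetry assumptions, we show that the free boundary is smooth outside a closed set of locally finite $(d-1)$-dimensional parabolic Hausdorff measure. The exponent is optimal. The proof combines the inner variational structure of these solutions with a one-sided minimality property inherited from the monotone flow. As a consequence, in two and three dimensions the flame front is smooth at all times outside a closed null set.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega_0\subset\R^d$, $d\geq2$, be a bounded open set with $C^1$ boundary, and let $u_0\ge 0$ be a Lipschitz function with $\{u_0>0\}=\Omega_0$. We consider the parabolic Bernoulli problem
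\begin{equation}\label{e.flame}
\begin{cases}
\partial_tu=\Delta u&\hbox{in }\{u>0\},\\
|\nabla u|=1&\hbox{on }\Gamma:=\partial\{u>0\}\cap\{t>0\},\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
which is formally the gradient flow of the Alt--Caffarelli energy \cite{AC}
\[J(u;B):=\int_B|\nabla u|^2+\one_{\{u>0\}}\,dx.\]
It describes a premixed flame in the limit of high activation energy, with $\Gamma$ the flame front.

Caffarelli and V\'azquez \cite{CV} constructed global weak solutions of \eqref{e.flame} as limits of a semilinear equation, for data that make the flow decrease in time. The natural conditions for this are
\begin{equation}\label{e.data}
u_0\in C^1(\overline{\Omega}_0),\qquad \Delta u_0\le0\ \hbox{ in }\Omega_0,\qquad|\nabla u_0|\le1\ \hbox{ on }\partial\Omega_0.
\end{equation}
We call such limits \emph{receding solutions}. Their positive phase shrinks, may change topology, and disappears in finite time. Singularities are therefore unavoidable, and the basic regularity question is how large the singular set can be.

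So far this question has been answered only under geometric assumptions. Concave data stay convex-supported and smooth until extinction \cite{Pet,DL}, and radial and nearly radial flames are described in \cite{GHV,AbCh}. For general limits of the semilinear equation, Weiss \cite{Weiss} described almost every point of the front at almost every time. His description allows for degenerate points, where the blow-up is zero, and for two-plane points, where it is $\alpha|x\cdot e|$. Andersson and Weiss \cite{AW} proved that flat fronts have a H\"older continuous normal. Recently Liu, Munoz and Zhao \cite{LMZ} showed that tangent flows are non-trivial at the first singular time of a classical solution, assuming a Type I bound on the Hessian. We are not aware of any earlier bound on the space-time dimension of the singular set of a general receding solution.

The corresponding question for mean convex mean curvature flow was answered by White \cite{White}, and Colding and Minicozzi \cite{CM} later improved his dimension bound to a measure bound. The purpose of this paper is to prove both statements for \eqref{e.flame}.

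Our starting point is the work of Abedin, Feldman and Stinson \cite{AFS} on the stationary problem. They use monotone semilinear flows to show that Perron's extremal solutions are inner variational solutions, and they combine this with one-sided minimality to restrict the possible blow-ups. We show that the same two structures can be used on the flow itself, at finite times.

Call a point of $\Gamma$ \emph{regular} if, near that point and after a rotation in space, $\{u>0\}=\{x_d>f(x',t)\}$ with $f\in C^\infty$, the function $u$ is $C^\infty$ up to $\Gamma$, and $|\nabla u|=1$ on $\Gamma$. The remaining points form the relatively closed \emph{singular set} $\Sigma$. A \emph{collapsing slab} is the self-similar solution which depends only on $x\cdot e$ and $t$ and is positive exactly on $\{|x\cdot e|<R_0\sqrt{-t}\}$. Our main result follows; Sections \ref{s.concepts} and \ref{s.symmetric} contain the precise definitions.

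\begin{theorem}\label{t.main}
Let $u$ be a receding solution of \eqref{e.flame} in $\R^d$, $d\ge2$.
\begin{enumerate}
\item\label{p.nondeg} At every point of $\Gamma$, every tangent flow is self-similar for $t<0$, and its profile has a non-empty connected positivity set. In particular there are no degenerate points and no two-plane points.
\item\label{p.size} For each $t_1>0$ there is a constant $C$ such that, for all $r\in(0,1]$, the set $\Sigma\cap\{t\ge t_1\}$ can be covered by $Cr^{1-d}$ parabolic balls of radius $r$. In particular
\[\cH_P^{d-1}(\Sigma\cap\{t\ge t_1\})<\infty.\]
\item\label{p.structure} At $\cH_P^{d-1}$-almost every point of $\Sigma$, every tangent flow is a collapsing slab. The projection of $\Sigma$ to $\R^d$ is countably $(d-1)$-rectifiable.
\end{enumerate}
\end{theorem}

Here $\cH_P^s$ is parabolic Hausdorff measure. For comparison, a smooth front has parabolic dimension $d+1$. In the physical dimensions the theorem shows that the front is completely smooth at most times.

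\begin{corollary}\label{c.times}
Let $u$ be a receding solution, let $\Sigma_t:=\{x:(x,t)\in\Sigma\}$, and let $\mathcal T:=\{t>0:\Sigma_t\neq\emptyset\}$.
\begin{enumerate}
\item If $d\in\{2,3\}$, then $\mathcal T$ is closed in $(0,\infty)$ and $\cH^{(d-1)/2}(\mathcal T)=0$. Thus $u$ is a classical solution on an open set of times of full measure.
\item If $d\ge4$, then $\cH^{d-3}(\Sigma_t)<\infty$ for almost every $t$.
\end{enumerate}
\end{corollary}

Besides Theorem \ref{t.main}, the corollary needs only two facts about blow-ups, so we prove it here.

\begin{proof}[Proof of Corollary \ref{c.times}]
The set $K:=\Sigma\cap\{t\geq t_1\}$ is compact (see Section \ref{s.pairs}), so $\mathcal T$ is closed.

(i) Fix $\theta>0$. Let $K_m$ be the set of $X\in K$ such that
\[t_X-t_Y\le\theta\|X-Y\|^2\quad\hbox{for all }Y\in\Sigma\hbox{ with }\|X-Y\|<1/m.\]
These sets increase to $K$. Indeed, if $X$ were in none of them, we could rescale by the distances to the offending points $Y$. By Corollary \ref{c.closed} this would give a tangent flow at $X$ with a singular point in $\{t\le-\theta\}$, contradicting Lemma \ref{l.static}.

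A subset of $K_m$ of diameter $r<1/m$ projects into a time interval of length $\theta r^2$. Hence the time projection of $K_m$ has $\cH^{(d-1)/2}$ measure at most $\theta^{(d-1)/2}\cH^{d-1}_P(K)$. Let $m\to\infty$, then $\theta\to0$, then $t_1\to0$.

(ii) Let $n_r(t)$ count the balls from Theorem \ref{t.main}\ref{p.size} that meet $\R^d\times\{t\}$. Then $\int r^{d-3}n_r(t)\,dt\le 2C$, and we conclude by Fatou's lemma.
\end{proof}

\begin{remark}
The exponent $d-1$ is optimal in every dimension. Take a radial $u_0$ satisfying \eqref{e.data} with $\Omega_0$ an annulus. The solution given by Lemma \ref{l.data} is radial. At the extinction time $\Gamma$ contains a sphere, and all of its points are singular. Hence $\cH^{d-1}_P(\Sigma)>0$.

We do not classify the tangent flows at the exceptional points in \ref{p.structure}. Even the uniqueness of the compact convex self-similar profile is open \cite{LMZ}, and our proof avoids this question. We also make no claim about solutions which are not decreasing in time. For those, \ref{p.nondeg} fails when two traveling waves collide \cite{AW}.
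\end{remark}

\subsection{Strategy of the proof}

At the semilinear level, the earlier time slices of a receding solution form a continuous family of supersolutions lying above the current slice. This makes each slice minimal with respect to upward perturbations. The property is the parabolic counterpart of the upward minimality of largest subsolutions in \cite{AFS}, and of one-sided minimization in \cite{White}.

Upward minimality does not by itself exclude the blow-up $u\equiv0$. In \cite{AFS} this case is handled by a two-dimensional non-degeneracy theorem. We treat all dimensions by applying upward minimality to a \emph{renormalized} blow-up, which we control with a Gaussian version of the frequency formula of Kriventsov and Weiss \cite{KW} (see also \cite{VW}). At a degenerate or two-plane point, the renormalized limit would be a positive eigenfunction of the Ornstein--Uhlenbeck operator with non-zero eigenvalue. This contradiction is the main step, and it gives \ref{p.nondeg}.

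Upward minimality also makes static blow-ups stable, so the theorem of Jerison and Savin \cite{JS} applies to them. It follows that the collapsing slab is the only singular self-similar blow-up with a $(d-1)$-dimensional set of centers. For \ref{p.size} and \ref{p.structure} we follow the method of Naber and Valtorta \cite{NV}, which was applied to stationary minimizers in \cite{EE}. Near a slab, the spatial projection is an isometry on the relevant singular points. This allows us to use the Euclidean discrete Reifenberg theorem. In contrast with \cite{CM}, we do not need uniqueness of tangent flows.

\subsection{Notation and conventions}

Points of space-time are written $X=(x,t_X)$, $Y=(y,t_Y)$, $Z=(z,t_Z)$. We set $\|(x,t)\|:=\max(|x|,|t|^{1/2})$, and $P_r(X)$ is the open ball for this metric. Hausdorff measures are defined by sums of powers of diameters, with no normalizing factor. The symbol $\nabla$ is the spatial gradient. Rescalings are
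\[u_{X_0,r}(x,t):=r^{-1}u(x_0+rx,t_0+r^2t),\qquad\chi_{X_0,r}(x,t):=\chi(x_0+rx,t_0+r^2t).\]
We write $d\gamma:=(4\pi)^{-d/2}e^{-|y|^2/4}dy$ and $\cL:=\Delta-\frac12y\cdot\nabla$. Unless we say otherwise, the constants $C,c>0$ depend only on $d$ and on the Lipschitz constant $L$ in \eqref{e.lip}.

\section{Solution concepts}\label{s.concepts}

\subsection{The semilinear approximation}

Fix $\beta\in C^\infty(\R)$ which is positive on $(0,1)$, zero elsewhere, monotone on each side of $\frac12$, and has integral $\frac12$. Put $\beta_\ep(s):=\ep^{-1}\beta(s/\ep)$ and $\cB_\ep(s):=\int_0^s\beta_\ep$. The equation
\begin{equation}\label{e.semi}
\partial_tu_\ep=\Delta u_\ep-\beta_\ep(u_\ep)
\end{equation}
is the gradient flow of $J_\ep(w;B):=\int_B|\nabla w|^2+2\cB_\ep(w)$. We write $\chi_\ep:=2\cB_\ep(u_\ep)\in[0,1]$.

\begin{definition}\label{d.receding}
A \emph{receding solution} of \eqref{e.flame} is a locally uniform limit, along a sequence $\ep\to0$, of bounded solutions of \eqref{e.semi} in $\R^d\times(0,\infty)$ whose initial data $g_\ep\ge0$ satisfy:
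\begin{enumerate}
\item the $g_\ep$ are uniformly Lipschitz and converge uniformly to $u_0$;
\item $\Delta g_\ep\le\beta_\ep(g_\ep)$ in the sense of distributions;
\item $\limsup_{\ep\to0}g_\ep(x)/\ep<1$ for every $x\notin\overline\Omega_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l.data}
Every $u_0$ satisfying \eqref{e.data} generates a receding solution.
\end{lemma}

The proof is in Appendix \ref{a.data}. By (ii) and the comparison principle, $\partial_tu_\ep\le0$. The Bernstein estimate of \cite[Theorem 4.1]{CV} (see also \cite[Appendix B]{AFS}) bounds $\nabla u_\ep$ uniformly. Testing \eqref{e.semi} with a cutoff times $\partial_tu_\ep$ gives $\int_t^{t+r^2}\!\int_{B_r(x)}(\partial_tu_\ep)^2\le Cr^d$. Averaging over $B_r(x)$ then yields
\begin{equation}\label{e.lip}
|u_\ep(X)-u_\ep(Y)|\le L\|X-Y\|
\end{equation}
with $L$ independent of $\ep$.

\subsection{Limit pairs}\label{s.pairs}

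We need a class of solutions which is closed under blow-up. We say that $(u_j,\chi_j)\to(u,\chi)$ if
\[u_j\to u\hbox{ locally uniformly},\qquad\nabla u_j\to\nabla u\hbox{ in }L^2_{\rm loc},\qquad\chi_j\to\chi\hbox{ in }L^1_{\rm loc}.\]
The following compactness result is due to \cite[Section 7]{CV} and \cite[Proposition 4.1]{Weiss}. Its proof is local; see \cite[Section 4]{AFS}.

\begin{lemma}\label{l.compact}
Let $u_j\geq0$ solve \eqref{e.semi} with $\ep_j\to0$ in $\R^d\times(a_j,\infty)$, where $a_j\to a\in[-\infty,\infty)$. Suppose that the $u_j$ are locally uniformly bounded, non-increasing in $t$, and satisfy \eqref{e.lip}. Then, along a subsequence, $(u_j,2\cB_{\ep_j}(u_j))\to(u,\chi)$ in $\R^d\times(a,\infty)$ and $\partial_tu_j\rightharpoonup\partial_tu$ in $L^2_{\rm loc}$. The function $u$ is caloric in $\{u>0\}$, we have $\one_{\{u>0\}}\le\chi\in\{0,1\}$ a.e., and
\begin{equation}\label{e.inner}
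\iint(|\nabla u|^2+\chi)\,\nabla\cdot\xi-2\nabla u\cdot D\xi\nabla u-2(\xi\cdot\nabla u)\partial_tu=0
\end{equation}
for all compactly supported $C^1$ vector fields $\xi(x,t)$.
\end{lemma}

We call any such $(u,\chi)$ a \emph{limit pair}, and often omit $\chi$. Its free boundary and singular set are denoted by $\Gamma(u)$ and $\Sigma(u)$. Rescalings of limit pairs are limit pairs. By a diagonal argument, every locally bounded sequence of limit pairs has a subsequence converging to a limit pair.

\begin{lemma}[Clearing out]\label{l.clear}
There is $\eta_0>0$ such that if a limit pair satisfies $\int_{-2}^{-1}\int_{B_1}\chi\le\eta_0$, then $u=0$ in $B_{1/2}\times[-\frac12,\infty)$.
\end{lemma}

This is a variant of a result in \cite[Section 10]{Weiss}; a short proof is in Appendix \ref{a.clear}.

For a receding solution we fix $\chi$ by passing to a subsequence. Definition \ref{d.receding}(iii) and monotonicity give $\chi=0$ for $x\notin\overline\Omega_0$. Applying Lemma \ref{l.clear} at a large scale shows that $u$ vanishes after a finite time. Hence $\Sigma\cap\{t\geq t_1\}$ is compact for every $t_1>0$.

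\subsection{The monotonicity formula}

We derive the formula of Weiss \cite{Weiss} in a form that keeps its two ingredients separate. Fix $X_0=(x_0,t_0)$ and set
\[\tau:=t_0-t,\qquad G:=(4\pi\tau)^{-d/2}e^{-|x-x_0|^2/4\tau},\qquad\dot u:=-\partial_tu+\frac{x-x_0}{2\tau}\cdot\nabla u.\]
Thus $\dot u$ is the $\tau$-derivative of $u$ at fixed $y=(x-x_0)/\sqrt\tau$. With integrals taken over $\R^d$ at time $t_0-\tau$, let
\[h:=\int u^2G,\qquad D:=\int|\nabla u|^2G,\qquad V:=\int(1-\chi)G,\qquad E:=D-V.\]

\begin{lemma}\label{l.identities}
For a limit pair, in the sense of distributions in $\tau$,
\begin{equation}\label{e.identities}
h'=2\int u\dot u\,G=2D,\qquad(\tau E)'\ge2\tau\int\dot u^2G-V.
\end{equation}
\end{lemma}

\begin{proof}
For a solution of \eqref{e.semi} we have $\dot u=-G^{-1}\nabla\cdot(G\nabla u)+\beta_\ep(u)$. Differentiating in the variables $(y,\tau)$ and integrating by parts gives
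\[h'=2\int u\dot u\,G=2D+2\int u\beta_\ep(u)G,\qquad(\tau E)'=2\tau\int\dot u^2G-V.\]
Moreover $0\le\int u\beta_\ep(u)G\le\ep\int\beta_\ep(u)G=\ep(\int uG)'$, which tends to zero in $L^1_{\rm loc}(d\tau)$. The second identity bounds $\dot u$ in $L^2(G\,dx\,d\tau)$ locally in $\tau$. We pass to the limit using Lemma \ref{l.compact} and weak lower semicontinuity; the Gaussian tails are controlled by \eqref{e.lip}.
\end{proof}

By \eqref{e.identities}, the function $\Psi:=1+E-h/(2\tau)$ satisfies
\begin{equation}\label{e.weiss}
\Psi'\ge2\int\Big(\dot u-\frac u{2\tau}\Big)^2G=\frac1{2\tau^2}\int\big((x-x_0)\cdot\nabla u+2(t-t_0)\partial_tu-u\big)^2G.
\end{equation}
Define
\[\Theta_u(X_0,r):=\int_1^2\Psi(sr^2)\,ds,\qquad\Theta_u(X_0):=\lim_{r\to0}\Theta_u(X_0,r).\]
The quantity $\Theta_u(X_0,r)$ is scale invariant and non-decreasing in $r$. It is jointly continuous in $X_0$, $r$ and the limit pair, and $|\Theta_u(X_0,r)|\le C$ when $u(X_0)=0$.

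If $\Theta_u(X_0,\cdot)$ is constant on $(0,\infty)$, then by \eqref{e.weiss} $u$ is \emph{self-similar about $X_0$}. This means that $u(x_0+x,t_0-\tau)=\sqrt\tau\,U(x/\sqrt\tau)$ for all $\tau>0$. The \emph{profile} $U$ is Lipschitz and solves $\cL U+\frac12U=0$ in $\{U>0\}$.

If $u$ is self-similar about both $0$ and $Y$, then
\begin{equation}\label{e.split}
u(Y+X)=u(X)\quad\hbox{whenever }t_X<0.
\end{equation}
Indeed, the two sides equal $u_{Y,r}(X)$ and $u_{0,r}(X)$ for every $r$, and these differ by at most $L\|Y\|/r$.

\subsection{Blow-ups}

Suppose that $u(X_0)=0$. A \emph{blow-up} of $u$ at $X_0$ is a limit $v$ of rescalings $u_{X_j,r_j}$ with $X_j\to X_0$ and $r_j\to0$. It is a \emph{tangent flow} if $X_j=X_0$ for all $j$. By monotonicity and continuity of $\Theta$, every blow-up satisfies
\begin{equation}\label{e.entropy}
\Theta_v(Y,r)\le\Theta_u(X_0)\quad\hbox{for all }Y\hbox{ and }r.
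\end{equation}
A tangent flow has $\Theta_v(0,\cdot)\equiv\Theta_u(X_0)$, so it is self-similar about $0$. For it $h$ is linear in $\tau$, hence $D=h/(2\tau)$ and
\begin{equation}\label{e.density}
\Theta_u(X_0)=\int\chi_v\,G\ \ge\ \gamma(\{U>0\})\quad\hbox{for a.e. }\tau>0.
\end{equation}

The next lemma collects the basic facts about the density; compare \cite[Section 10]{Weiss}. By a \emph{half-plane solution} we mean a pair $((x\cdot e)_+,\one_{\{x\cdot e>0\}})$ on $\R^{d+1}$ with $|e|=1$.

\begin{lemma}\label{l.profile}
Let $u$ be a limit pair with $u(X_0)=0$, and let $v$ be a tangent flow at $X_0$ with profile $U$.
\begin{enumerate}
\item If $U\equiv0$, then $\Theta_u(X_0)\in\{0,1\}$. If $X_0\in\Gamma(u)$, then $\frac12\le\Theta_u(X_0)\le1$.
\item If $X_0\in\Gamma(u)$ and $\Theta_u(X_0)<1$, then $\{U>0\}$ is non-empty and connected. If in addition $\{U>0\}$ contains, or is contained in, a half-space $H=\{y\cdot e>0\}$, then $v$ is the half-plane solution in direction $e$.
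\end{enumerate}
\end{lemma}

\begin{proof}
If $U\equiv0$, then \eqref{e.inner} gives $\nabla\chi_v=0$ for $t<0$, so the density is $0$ or $1$ by \eqref{e.density}. If the density is $0$, Lemma \ref{l.clear} shows that $u$ vanishes near $X_0$.

Suppose that $U\not\equiv0$, and let $A$ be a component of $\{U>0\}$. Testing the equation with $U\one_A$ shows that the first Dirichlet eigenvalue of $-\cL$ on $A$ is at most $\frac12$. By Ehrhard's inequality \cite{Ehr}, half-spaces minimize this eigenvalue among open sets of given Gaussian measure. On $H$ the first eigenvalue is $\frac12$, with eigenfunction $y\cdot e$, and on smaller half-spaces it is strictly larger. Hence $\gamma(A)\geq\frac12$. With \eqref{e.density}, this proves (i) and the first claim of (ii).

If $H\subset\{U>0\}$, testing the equation on $H$ with $y\cdot e$ gives $\int_{\partial H}Ue^{-|y|^2/4}=0$. By connectedness, $\{U>0\}=H$. So in both cases of (ii), $U$ vanishes outside $H$ and has Rayleigh quotient $\frac12$. Therefore $U=\alpha(y\cdot e)_+$ with $\alpha>0$. By \eqref{e.inner}, for a.e.\ $t<0$ the function $\chi_v(\cdot,t)$ is constant outside $H$, with value $1-\alpha^2$. Thus $\alpha=1$ and $\Theta_u(X_0)=\frac12$. By monotonicity, $\chi_v=0$ outside $H$ at all times.

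It remains to identify $v$ for $t>0$. If $Y\in\Gamma(v)$, then (i) and \eqref{e.entropy} give $\Theta_v(Y,\cdot)\equiv\frac12$. By \eqref{e.split}, $v(Y+X)=(x\cdot e)_+$ for $t_X<0$. Taking $t_X$ very negative gives $y\cdot e=0$. Hence $v>0$ on $H\times\R$, so $(0,s)\in\Gamma(v)$ for every $s$. Taking $Y=(0,s)$ gives $v=(x\cdot e)_+$ for $t<s$.
\end{proof}

\subsection{Flat points}

We call a limit pair \emph{non-degenerate} if $\Theta_u<1$ at every point of $\Gamma(u)$.

\begin{proposition}\label{p.flat}
If non-degenerate limit pairs $u_j$ converge to a half-plane solution, then $\Sigma(u_j)\cap P_{1/2}=\emptyset$ for large $j$.
\end{proposition}

This is essentially the theorem of Andersson and Weiss \cite{AW}. Since our class of solutions is slightly different and we want $C^\infty$ regularity, we give a proof by De Silva's method \cite{DS} in Appendix \ref{a.flat}.

\begin{corollary}\label{c.closed}
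\begin{enumerate}
\item A free boundary point of a non-degenerate limit pair is regular if and only if some tangent flow there is a half-plane solution.
\item Let non-degenerate limit pairs $u_j$ converge to $v$, where $\Theta_v<1$ everywhere. If $X_j\in\Sigma(u_j)$ and $X_j\to X$, then $X\in\Sigma(v)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Proposition \ref{p.flat} and Lemma \ref{l.profile}(ii). In (ii) we have $v(X)=0$ and $\frac12\le\Theta_v(X)<1$, so $X\in\Gamma(v)$ by Lemma \ref{l.profile}(i). Suppose that $X$ is regular. If $r_j\to0$ slowly enough, then $(u_j)_{X,r_j}$ converges to a half-plane solution and $\|X_j-X\|/r_j\to0$. This contradicts Proposition \ref{p.flat}.
\end{proof}

\section{Directional minimality and non-degeneracy}

From now on $u$ is a receding solution, $u_\ep$ are its approximations, and $\Theta:=\Theta_u$.

\subsection{Time slices are upward minimizers}

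As in \cite{AFS}, we use the lattice identity
\begin{equation}\label{e.lattice}
J_\ep(\max\{a,b\};B)+J_\ep(\min\{a,b\};B)=J_\ep(a;B)+J_\ep(b;B).
\end{equation}

\begin{lemma}\label{l.up}
Let $t>0$ and let $B$ be a ball. If $w$ is Lipschitz, $u_\ep(\cdot,t)\le w\le g_\ep$ in $B$, and $w=u_\ep(\cdot,t)$ on $\partial B$, then $J_\ep(u_\ep(\cdot,t);B)\le J_\ep(w;B)$.
\end{lemma}

\begin{proof}
Write $a_s:=u_\ep(\cdot,s)$ and $w_s:=\min\{w,a_s\}$, so that $w_0=w$ and $w_t=a_t$. For $0\le s'<s\le t$ put $\phi:=(w_{s'}-a_s)_+$. Then $0\le\phi\le a_{s'}-a_s$ and $\phi=0$ on $\partial B$. Let $\Lambda:=\|\beta_\ep'\|_\infty$. By \eqref{e.lattice} and Taylor's formula,
\[J_\ep(w_{s'};B)-J_\ep(w_s;B)=J_\ep(a_s+\phi;B)-J_\ep(a_s;B)\ge-2\int_B\phi\,\partial_tu_\ep(\cdot,s)-\Lambda\int_B\phi^2.\]
The first term on the right is non-negative. By \eqref{e.lip}, $\int_B\phi^2\le L\sqrt{s-s'}\int_B(a_{s'}-a_s)$. Sum over a partition of $[0,t]$ and let the mesh tend to zero.
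\end{proof}

\begin{corollary}\label{c.up}
\begin{enumerate}
\item For a.e.\ $t>0$ the following holds. If $B$ is a ball, $\phi\ge0$ is Lipschitz and vanishes on $\partial B$, and $u(\cdot,t)+\phi<u_0$ on $\overline B$, then at time $t$
\begin{equation}\label{e.up}
-2\int_B\nabla u\cdot\nabla\phi\le\int_B|\nabla\phi|^2+\int_B(1-\chi).
\end{equation}
\item Let $v$ be a blow-up of $u$ at a point $X_0\in\Gamma$ with $x_0\in\Omega_0$, and let $t\in\R$. Then $J(v(\cdot,t);B)\le J(w;B)$ for every ball $B$ and every Lipschitz $w\ge v(\cdot,t)$ that equals $v(\cdot,t)$ on $\partial B$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Along a subsequence, $\chi_\ep(\cdot,t)\to\chi(\cdot,t)$ in $L^1_{\rm loc}$ for a.e.\ $t$. Apply Lemma \ref{l.up} to $w=u_\ep(\cdot,t)+\phi$, use $2\cB_\ep\le1$, and let $\ep\to0$.

(ii) By a diagonal argument, $v(\cdot,t)$ is the locally uniform limit of time slices $a_j$ of rescaled semilinear solutions, with parameters $\ep_j\to0$. The rescaled initial data tend to $+\infty$ locally uniformly because $u_0(x_0)>0$.

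Let $w^\delta:=(w-\delta)_+$. For large $j$, Lemma \ref{l.up} applies to $\max\{a_j,w^\delta\}$. Then \eqref{e.lattice} gives
\[J_{\ep_j}(\min\{a_j,w^\delta\};B)\le J_{\ep_j}(w^\delta;B)\le J(w;B).\]
Let $j\to\infty$ and then $\delta\to0$, using weak lower semicontinuity and Fatou's lemma.
\end{proof}

\subsection{There are no points of density one}

\begin{proposition}\label{p.density}
We have $\Theta(X_0)<1$ for every $X_0\in\Gamma$. Moreover, if $X_0\in\Sigma$, then $x_0\in\Omega_0$.
\end{proposition}

\begin{proof}
Every $X_0\in\Gamma$ has $x_0\in\overline\Omega_0$. If $x_0\in\partial\Omega_0$, then for each tangent flow $v$ both $v$ and $\chi_v$ vanish on a half-space. By \eqref{e.density} and Lemma \ref{l.profile}, the density is $\frac12$ and $v$ is a half-plane solution. So the second assertion follows from the first and Corollary \ref{c.closed}(i).

Suppose now, for a contradiction, that $x_0\in\Omega_0$ and $\Theta(X_0)=1$.

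\emph{Step 1: A frequency formula.} Since $X_0\in\Gamma$ and $u$ is non-increasing in time, $h(\tau)>0$ for $\tau\in(0,t_0)$. Set
\[N:=\frac{2\tau E}h,\qquad\cV:=\frac{2\tau V}h,\qquad\mathcal R:=\frac{\tau^2}h\int\Big(\dot u-\frac Dhu\Big)^2G.\]
The inequality $\Psi\ge1$ says exactly that $N\ge1$. By \eqref{e.identities}, $h$ is Lipschitz, $\tau E$ is locally of bounded variation, and $\int\dot u^2G=D^2/h+h\mathcal R/\tau^2$. Therefore
\[\tau N'\ge\frac{4\tau^2}h\int\dot u^2G-\cV-\frac{4\tau^2ED}{h^2}=4\mathcal R+\cV\,(N+\cV-1)\ge4\mathcal R+\cV^2.\]
Hence $N$ is non-decreasing and has a limit $2\lambda\ge1$ as $\tau\to0$. Also $4\mathcal R+\cV^2$ is integrable near $0$ with respect to $d\tau/\tau$. We can thus choose $\tau_j\to0$ such that \eqref{e.up} holds at the times $t_0-\tau_j$ and
\[\mathcal R(\tau_j)\to0,\qquad\cV(\tau_j)\to0,\qquad N(\tau_j)\to2\lambda.\]

\emph{Step 2: Renormalization.} Let $w_j(y):=h(\tau_j)^{-1/2}u(x_0+\sqrt{\tau_j}\,y,t_0-\tau_j)$. Then
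\[\int w_j^2\,d\gamma=1,\qquad\int|\nabla w_j|^2d\gamma=\tfrac12(N+\cV)(\tau_j)\to\lambda.\]
The embedding $H^1(\gamma)\subset L^2(\gamma)$ is compact. So a subsequence converges to some $w\geq0$ weakly in $H^1(\gamma)$ and strongly in $L^2(\gamma)$, and $w\not\equiv0$.

Let $f_j$ be the function $\tau_jh(\tau_j)^{-1/2}\dot u$ written in the variable $y$. The heat equation and $\mathcal R(\tau_j)\to0$ give
\begin{equation}\label{e.wj}
-\cL w_j=f_j\ \hbox{ in }\{w_j>0\},\qquad f_j\to\lambda w\ \hbox{ in }L^2(\gamma).
\end{equation}

\emph{Step 3: The limit is positive.} We have $h(\tau)\le C\tau$ and $u_0(x_0)>0$. So for large $j$ we may apply \eqref{e.up} to any uniformly bounded sequence of Lipschitz functions $\phi_j\ge0$ supported in a fixed ball $B_R$. After rescaling it reads
\begin{equation}\label{e.upj}
-2\int\nabla w_j\cdot\nabla\phi_j\,dy\le\int|\nabla\phi_j|^2dy+C_R\cV(\tau_j).
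\end{equation}
Take $\phi_j=s\zeta$ with $0\le\zeta\in C_c^\infty$, let $j\to\infty$, and then let $s\to0$. This shows that $w$ is superharmonic. Hence for each $R$ there is $c>0$ with $w\ge c$ a.e.\ in $B_R$.

\emph{Step 4: The limit equation holds everywhere.} The functions $p_j:=(c-w_j)_+$ tend to zero in $L^2(B_R)$. Take $\phi_j=\zeta^2p_j$ in \eqref{e.upj}, where $\zeta\in C_c^\infty(B_R;[0,1])$. We obtain
\[\int(2\zeta^2-\zeta^4)|\nabla p_j|^2dy\le o(1).\]
Thus $\nabla p_j\to0$ in $L^2_{\rm loc}(B_R)$.

Now let $\zeta\in C_c^\infty(B_R)$ be arbitrary. The Lipschitz function $\zeta\min\{w_j,c\}=\zeta(c-p_j)$ vanishes on $\{w_j=0\}$, so it is a test function for \eqref{e.wj}:
\[\int(c-p_j)\nabla w_j\cdot\nabla\zeta\,d\gamma+\int\zeta|\nabla p_j|^2d\gamma=\int(c-p_j)f_j\zeta\,d\gamma.\]
In the limit, $\int\nabla w\cdot\nabla\zeta\,d\gamma=\lambda\int w\zeta\,d\gamma$. Since $R$ is arbitrary, we can let $\zeta\to1$ in $H^1(\gamma)$ and find $\lambda\int w\,d\gamma=0$. This contradicts $\lambda\ge\frac12$ and $w>0$.
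\end{proof}

\section{Blow-ups with many symmetries}\label{s.symmetric}

Let $\cF$ be the family of all blow-ups of $u$ at points of $\Sigma$. It is closed under translations and, by a diagonal argument, under taking tangent flows. By Proposition \ref{p.density} and \eqref{e.entropy}, each $v\in\cF$ has $\Theta_v<1$ everywhere and satisfies Corollary \ref{c.up}(ii).

If $v\in\cF$ is self-similar about $0\in\Gamma(v)$, then it agrees for $t<0$ with its tangent flows at $0$. So Lemma \ref{l.profile}(ii) applies to its profile.

\subsection{Static blow-ups}

\begin{lemma}\label{l.static}
Let $v\in\cF$ be self-similar about $0\in\Gamma(v)$ and independent of time for $t<0$. If its profile is invariant under translations in a subspace of codimension at most $4$, then $0$ is a regular point of $v$.

Consequently, if $d\le4$, tangent flows of $u$ at points of $\Sigma$ have no singular points in $\{t<0\}$.
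\end{lemma}

\begin{proof}
The profile $U$ is $1$-homogeneous and harmonic in the connected cone $\{U>0\}$. Take a counterexample whose subspace $W$ of invariance has the smallest possible codimension $m\le4$. If $m\le2$, then $\{U>0\}$ is a half-space, so $0$ is regular by Lemma \ref{l.profile} and Corollary \ref{c.closed}. Hence $m\in\{3,4\}$.

Let $y\in\partial\{U>0\}\setminus W$. The tangent flows of $v$ at $(y,-1)$ are static and invariant along $W\oplus\R y$. By the minimality of $m$ they are half-plane solutions, so $(y,-1)$ is regular. Thus the restriction of $U$ to $W^\perp\simeq\R^m$ is a homogeneous solution of the stationary Bernoulli problem whose free boundary is smooth away from the origin.

Let $\phi\ge0$ be smooth with compact support in $\R^d\setminus W$. Extend $U|_{\{U>0\}}$ smoothly across the free boundary near the support of $\phi$, with negative values on the other side. Let $U_s$ be this extension plus $s\phi$. For small $s\geq0$, $(U_s)_+$ is an upward competitor for $U$, and
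\[\frac d{ds}J((U_s)_+;B)=-2\int_{\{U_s>0\}}\phi\,\Delta U_s+\int_{\partial\{U_s>0\}}\phi\,\big(|\nabla U_s|^{-1}-|\nabla U_s|\big).\]
This vanishes at $s=0$. By Corollary \ref{c.up}(ii) its derivative at $s=0$ is non-negative, which means
\begin{equation}\label{e.stable}
\int_{\partial\{U>0\}}(-U_{\nu\nu})\phi^2\le\int_{\{U>0\}}|\nabla\phi|^2,\qquad\nu=\nabla U.
\end{equation}
The sign condition on $\phi$ is removed by approximating $|\phi|$. Using slowly varying cutoffs along $W$, we obtain \eqref{e.stable} on $\R^m\setminus\{0\}$.

By \cite[Theorem 1.1]{JS} (and \cite{CJK} for $m=3$), a homogeneous solution in dimension $m\le4$ with smooth cross-section which satisfies \eqref{e.stable} equals $(x\cdot e)_+$. So $0$ is regular, a contradiction.

For the last statement, a self-similar $v$ is locally Lipschitz in time for $t<0$. Its tangent flows at negative times are therefore static, and the first part applies to them with $W=\{0\}$.
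\end{proof}

\subsection{The collapsing slab}

The function
\[F(s):=\frac2se^{s^2/4}-\int_0^se^{\sigma^2/4}d\sigma\qquad(s>0)\]
satisfies $F'(s)=-2s^{-2}e^{s^2/4}$ and $F(\sqrt2)>0$. It therefore has a unique zero $R_0$, and $R_0>\sqrt2$. Let $\varsigma$ be the continuous even function equal to $\frac12R_0e^{-R_0^2/4}\,sF(s)$ on $(0,R_0]$ and to $0$ on $[R_0,\infty)$. The \emph{collapsing slab} in direction $e$ is
\[S_e(x,t):=\sqrt{-t}\;\varsigma\big(x\cdot e/\sqrt{-t}\big)\ \hbox{ for }t<0,\qquad S_e:=0\ \hbox{ for }t\geq0,\]
with $\chi=\one_{\{S_e>0\}}$. Its singular set is $e^\perp\times\{0\}$. At these points $\Theta_{S_e}(\cdot,r)$ equals $\Theta_S:=\gamma(\{|y_1|<R_0\})$ for every $r$.

\begin{lemma}\label{l.slab}
If $v\in\cF$ is self-similar about $0\in\Sigma(v)$ and its profile depends only on $y\cdot e$, then $v=S_e$.
\end{lemma}

This reduces to a known fact about an ODE (see the footnote to \cite[Theorem 1.3]{LMZ}). We include the computation in Appendix \ref{a.slab}.

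\section{Coverings of the singular set}

Fix $t_1>0$ and write $K:=\Sigma\cap\{t\geq t_1\}$ and $k:=d-1$. All scales below are small enough, in terms of $t_1$, for the quantities involved to be defined.

\begin{definition}
For $Z\in K$, a scale $r$ is \emph{$\eta$-good at $Z$} if
\[|\Theta(Z,r/2)-\Theta_S|\le\eta,\qquad|\Theta(Z,2r)-\Theta_S|\le\eta,\qquad\min_{|e|=1}\sup_{P_3}|u_{Z,r}-S_e|\le\eta.\]
Otherwise it is \emph{$\eta$-bad}. Being $\eta$-good is a closed condition on $(Z,r)$.
\end{definition}

\subsection{Good scales}

Let $\omega(Y,r):=\Theta(Y,2r)-\Theta(Y,r/2)$. If the scales $r_1<r_2$ are $\eta$-good at $Y$, then
\begin{equation}\label{e.telescope}
\int_{r_1}^{r_2}\omega(Y,s)\frac{ds}s\le(\log4)\big(\Theta(Y,2r_2)-\Theta(Y,r_1/2)\big)\le C\eta.
\end{equation}

\begin{lemma}\label{l.good}
Suppose that $\eta$ is small and $r$ is $\eta$-good at $Z$.
\begin{enumerate}
\item If $Y\in K$, $\|Y-Z\|=r$ and $t_Y\le t_Z$, then $|y-z|=r$.
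\item There is an affine hyperplane $\Pi\subset\R^d$ with $\dist(y,\Pi)^2\le Cr^2\omega(Y,r)$ for all $Y\in K\cap P_r(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $Z=0$ and $r=1$. Since $R_0>\sqrt2$, we have $S_e\geq c$ on $\overline B_{\sqrt2}\times[-4,-1]$. So $u>0$ there when $\eta$ is small. This excludes $t_Y=-1$ in (i), and so $|y|=1$.

For (ii), let $Q:=B_1\times(-3,-2)$. By interior estimates, $u$ is $C\eta$-close to $S_e$ in $C^1(Q)$. The functions $\partial_eS_e$ and $\partial_tS_e$ are non-zero and orthogonal in $L^2(Q)$, since one is odd and the other is even in $x\cdot e$. Let $\zeta$ be the component of $\partial_eu$ orthogonal to $\partial_tu$ in $L^2(Q)$, and let $p:=\int_Q\zeta\nabla u$. Then $\|\zeta\|_{L^2(Q)}\le C$ and $p\cdot e\ge c$.

For $Y\in P_1$ put $f_Y:=(x-y)\cdot\nabla u+2(t-t_Y)\partial_tu-u$. On $Q$ we have $1<t_Y-t<4$, so \eqref{e.weiss} gives $\int_Qf_Y^2\le C\omega(Y,1)$. On the other hand,
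\[\int_Q\zeta f_Y=\int_Q\zeta f_0-p\cdot y.\]
The claim follows from the Cauchy--Schwarz inequality, with $\Pi:=\{y:p\cdot y=\int_Q\zeta f_0\}$.
\end{proof}

For a measure $\mu$ on $\R^d$, the Jones numbers are
\[b_\mu(x,s)^2:=\inf_\Pi s^{-k-2}\int_{B_s(x)}\dist(y,\Pi)^2d\mu(y),\]
where $\Pi$ ranges over affine hyperplanes. We use the discrete Reifenberg theorem of \cite[Theorem 3.4]{NV} in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{Mis}}]\label{t.reif}
Let $B_{r_i}(x_i)$ be disjoint balls contained in $B_2$, and let $\mu=\sum_ir_i^k\delta_{x_i}$. Suppose that
\[\int_{B_r(x)}\int_0^rb_\mu(y,s)^2\,\frac{ds}s\,d\mu(y)\le Ar^k\quad\hbox{for all }B_r(x)\subset B_2.\]
Then $\mu(B_1)\le C(d)\max\{1,A^{1/2}\}$.
\end{theorem}

\begin{proposition}\label{p.pack}
There are $\eta_1>0$ and $C_1\ge2^k$ with the following property. Let $\mathcal Z\subset K\cap P_R(X)$ be a finite set with radii $r_Z\in(0,2R]$. Suppose that $\|Z-Z'\|\geq\max\{r_Z,r_{Z'}\}$ for $Z\neq Z'$, and that every scale in $[r_Z,2R]$ is $\eta_1$-good at $Z$. Then
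\[\sum_{Z\in\mathcal Z}r_Z^k\le C_1R^k.\]
\end{proposition}

\begin{proof}
We may assume that $\mathcal Z$ has at least two points. Lemma \ref{l.good}(i), applied at the later of two points, shows that $|z-z'|=\|Z-Z'\|$ on $\mathcal Z$. In particular the balls $B_{r_Z/2}(z)$ are disjoint.

Let $\mu:=\sum r_Z^k\delta_z$. Call a ball \emph{crowded} if it contains at least two atoms of $\mu$, and let $M<\infty$ be the supremum of $s^{-k}\mu(B_s(x'))$ over crowded balls. All atoms lie in one ball of radius $R$, so the supremum may be restricted to $s\le R$. It suffices to bound $M$.

For an atom $z$ we have $b_\mu(z,s)=0$ unless $B_s(z)$ is crowded. If it is crowded, then every atom $y\in B_s(z)$ has another atom at distance less than $s$. Hence $r_Y<s$ and $B_s(y)$ is crowded. For $s\le2R$, Lemma \ref{l.good}(ii) then gives
\begin{equation}\label{e.jones}
b_\mu(z,s)^2\le Cs^{-k}\int_{B_s(z)}\omega(Y,s)\,d\mu(y).
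\end{equation}
By Fubini's theorem and \eqref{e.telescope}, for $r\le2R$,
\[\int_{B_r(x')}\int_0^rb_\mu(z,s)^2\frac{ds}s\,d\mu(z)\le CM\int_{B_{2r}(x')}\int_{\min\{r_Y,r\}}^r\omega(Y,s)\frac{ds}s\,d\mu(y)\le CM\eta_1\,\mu(B_{2r}(x')).\]
The left side vanishes unless $B_{2r}(x')$ is crowded, so it is at most $CM^2\eta_1r^k$.

Now take a crowded ball $B_s(x')$ with $s\le R$. The balls $B_{r_Z/2}(z)$ with $z\in B_s(x')$ lie in $B_{2s}(x')$. Applying Theorem \ref{t.reif} to them and taking the supremum, we get $M\le C\max\{1,M\sqrt{\eta_1}\}$. For small $\eta_1$ this gives $M\le C$.
\end{proof}

\subsection{Bad scales}

At a bad scale, the points whose density is nearly constant lie close to a set of lower dimension.

\begin{proposition}\label{p.bad}
There is $C_0=C_0(d)\geq1$ such that for all $\eta,\rho\in(0,1)$ there is $\delta\in(0,\rho)$, depending also on $u$ and $t_1$, with the following property. If $Z\in K$ and $r\le\delta^2$ is $\eta$-bad at $Z$, then
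\[A_\delta(Z,r):=\{Y\in K\cap P_{2r}(Z):\Theta(Y,r/\delta)-\Theta(Y,\delta r)\le\delta\}\]
can be covered by $C_0\rho^{1-k}$ parabolic balls of radius $\rho r$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $Z_j,r_j$ with $\delta_j\to0$. Since $K$ is compact, a subsequence of $u_{Z_j,r_j}$ converges to some $v\in\cF$. By Corollary \ref{c.closed}, $0\in\Sigma(v)$.

Let $\mathcal C\subset\overline P_2$ be the compact set of subsequential limits of points of the rescaled sets $A_{\delta_j}(Z_j,r_j)$. Each point of $\mathcal C$ lies in $\Sigma(v)$, and $v$ is self-similar about it. It suffices to cover $\mathcal C$ by $C_0\rho^{2-d}$ open balls of radius $\rho$, since these balls then cover the rescaled sets for large $j$.

We may assume $\mathcal C\ne\emptyset$. Translate so that a point of $\mathcal C$ with the largest time coordinate becomes the origin. For $Y\in\mathcal C$, \eqref{e.split} and self-similarity give
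\[v(x+\lambda y,t+\lambda^2t_Y)=v(x,t)\qquad(t<0,\ \lambda>0).\]
Differentiating at $\lambda=0$ gives $y\cdot\nabla v=0$, and then $t_Y\,\partial_tv=0$, in $\{t<0\}$. Let $W$ be the span of these vectors $y$. There are three cases.

If some $t_Y\neq0$, then $v$ is static for $t<0$. By Lemma \ref{l.static}, $\dim W\le d-5$. The bounded set $\mathcal C\subset W\times\R$ is then covered by $C\rho^{3-d}$ balls.

If $\mathcal C\subset W\times\{0\}$ and $\dim W\le d-2$, then $C\rho^{2-d}$ balls suffice.

If $\dim W\geq d-1$, then $v=S_e$ by Lemma \ref{l.slab}. The original origin is a singular point of $v$, and $S_e$ is invariant under translations along its singular set. So $u_{Z_j,r_j}\to S_e$, and $r_j$ is $\eta$-good at $Z_j$ for large $j$. This case therefore does not occur.
\end{proof}

\section{Proof of the main theorem}

Part \ref{p.nondeg} of Theorem \ref{t.main} follows from Proposition \ref{p.density} and Lemma \ref{l.profile}(ii).

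\subsection{The size of the singular set}\label{s.size}

Let $\rho:=1/(2C_0C_1)$, and let $\delta$ be given by Proposition \ref{p.bad} with $\eta=\eta_1$. To prove \ref{p.size}, it is enough to find $C_*$ such that
\begin{equation}\label{e.count}
s^k\,\#A\le C_*R^k
\end{equation}
whenever $0<s\le R\le\delta^2/2$ and $A\subset K$ is an $s$-separated set contained in a ball of radius $R$.

Fix $s$. For $\vartheta\in\R$, let $\Phi(\vartheta)$ be the supremum of $(s/R)^k\#A$ over those pairs $(A,R)$ for which, in addition,
\[\Theta(Y,2R/\delta)\le\vartheta\quad\hbox{for all }Y\in A.\]
Since $s$ is fixed, $\Phi$ is finite. By Lemma \ref{l.profile}, $\Phi(\vartheta)=0$ for $\vartheta<\frac12$. Let $(A,R)$ be admissible for $\Phi(\vartheta)$.

\emph{Step 1: Stopping radii.} If the scale $2R$ is bad at some $Z\in A$, let $\mathcal Z:=\{Z\}$ and $r_Z:=2R$. Otherwise, for each $Z\in A$ let $r_Z$ be the smallest number in $[s,2R]$ such that all scales in $[r_Z,2R]$ are good at $Z$. Select a point with the largest $r_Z$, discard the points of $P_{r_Z}(Z)$, and repeat. Let $\mathcal Z$ be the set of selected points.

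By Proposition \ref{p.pack}, in both cases
\begin{equation}\label{e.cover}
A\subset\bigcup_{Z\in\mathcal Z}P_{r_Z}(Z),\qquad\sum_{Z\in\mathcal Z}r_Z^k\le C_1R^k.
\end{equation}

\emph{Step 2: Counting in one ball.} If $r_Z=s$, then $P_{r_Z}(Z)$ contains only one point of $A$. Otherwise there is a bad scale $r\in(r_Z/2,r_Z]$ with $r\geq s$. We split the points of $A\cap P_{2r}(Z)$ into two groups.

The points in $A_\delta(Z,r)$ lie in $C_0\rho^{1-k}$ balls of radius $\rho r\le R$. If $\rho r\geq s$, each such ball contains at most $\Phi(\vartheta)(\rho r/s)^k$ of them.

The other points satisfy $\Theta(Y,\delta r)\le\vartheta-\delta$. They lie in $C(\delta)$ balls of radius $\delta^2r/2$. If this radius is at least $s$, each such ball contains at most $\Phi(\vartheta-\delta)(r/s)^k$ of them.

A ball of radius less than $s$ contains at most $C(d)$ points of $A$. So in all cases
\[s^k\,\#(A\cap P_{r_Z}(Z))\le\Big[C_0\rho\,\Phi(\vartheta)+C(\delta)\big(1+\Phi(\vartheta-\delta)\big)\Big]r_Z^k.\]

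\emph{Step 3: Iteration.} Summing over $\mathcal Z$ and using \eqref{e.cover} and the choice of $\rho$, we get
\[\Phi(\vartheta)\le\tfrac12\Phi(\vartheta)+C(\delta)\big(1+\Phi(\vartheta-\delta)\big).\]
Recall that $\Theta(Y,r)\le C$ for $Y\in K$. After at most $C/\delta$ iterations we obtain \eqref{e.count}, with $C_*$ independent of $s$. This proves \ref{p.size}.\qed

\subsection{The structure of the singular set}

We now prove \ref{p.structure}.

\emph{Step 1: Tangent flows.} Fix $\eta\le\eta_1$. Let $K^\eta$ be the set of points of $K$ that have arbitrarily small $\eta$-bad scales. We claim that $\cH^k_P(K^\eta)=0$.

Let $\rho'\in(0,\frac12)$, and let $\delta'$ be given by Proposition \ref{p.bad} for $\eta$ and $\rho'$. The sets
\[E_m:=\{Y\in K^\eta:\Theta(Y,1/m)-\Theta(Y)\le\delta'\}\]
increase to $K^\eta$. Fix $m$ and a ball $P_R(X)$ with $2R\le\min\{\delta^2,\delta'^2,\delta'/m\}$. For $s_0>0$, let $E'$ be the set of points of $E_m\cap P_R(X)$ that have an $\eta$-bad scale in $[s_0,2R]$.

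Apply Steps 1 and 2 of Section \ref{s.size}, with parameters $\eta,\rho',\delta'$, to an $s$-separated set $A\subset E'$ with $s<\rho's_0/2$. Every $r_Z$ is at least $s_0$, and the second group of points is empty by the definition of $E_m$. Using \eqref{e.count} in each ball of radius $\rho'r$, we find $s^k\#A\le C_0C_1C_*\rho'R^k$. Let $s\to0$ and then $s_0\to0$. This gives
\[\cH_P^k(E_m\cap P_R(X))\le2^kC_0C_1C_*\rho'R^k\]
for all small $R$. Summing over efficient covers of $E_m$, we get $\cH^k_P(E_m)\le2^kC_0C_1C_*\rho'\,\cH_P^k(E_m)$. The measure is finite by \ref{p.size}, so it is zero if $\rho'$ was chosen small. This proves the claim.

Taking a sequence $\eta\to0$, we see that at almost every point of $K$ each tangent flow agrees with some $S_e$ on $P_3$. By self-similarity and monotonicity in time, it equals $S_e$.

\emph{Step 2: Rectifiability.} The spatial projection $\pi$ is $1$-Lipschitz. By Step 1, it suffices to consider a compact set $K'\subset K$ of diameter at most $r_0$, at whose points all scales up to $r_0$ are $\eta_1$-good. By Lemma \ref{l.good}(i), $\pi$ is an isometry on $K'$.

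Let $\mu$ be the restriction of $\cH^k$ to $\pi(K')$. By \eqref{e.count}, $\mu(B_s(x))\le CC_*s^k$ for small $s$, and Lemma \ref{l.good}(ii) gives \eqref{e.jones} for this measure. Fubini's theorem and \eqref{e.telescope} then show that
\[\int_0^{r_0}b_\mu(z,s)^2\,\frac{ds}s<\infty\quad\hbox{for $\mu$-a.e. }z.\]
By the theorem of Azzam and Tolsa \cite{AT}, a measurable set of finite $\cH^k$ measure with this property is countably $k$-rectifiable. Letting $t_1\to0$ completes the proof of Theorem \ref{t.main}.\qed

\appendix

\section{Additional proofs}

\subsection{Proof of Lemma \ref{l.data}}\label{a.data}

As in \cite{CV,AFS}, we compose $u_0$ with a one-dimensional profile. For $\kappa\in(0,1)$, let $\psi''=\beta(\psi)$ with $\psi(0)=\kappa$ and $\psi'(0)=0$. On $[0,\infty)$ we have $0\le\psi'\le1$. After reaching the value $1$, $\psi$ is affine with slope $a_\kappa:=(1-2\cB_1(\kappa))^{1/2}$.

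Put $g:=\ep\psi((1-\kappa)u_0/\ep)$. Since $\psi'(0)=0$ and $u_0$ is superharmonic in $\Omega_0$,
\[\Delta g\le(1-\kappa)^2|\nabla u_0|^2\beta_\ep(g)\quad\hbox{in }\mathcal D'(\R^d).\]
The right side is supported in $\{u_0\le C_\kappa\ep\}$. There $(1-\kappa)|\nabla u_0|\le1$ if $\ep$ is small in terms of $\kappa$. Also $|g-(1-\kappa)a_\kappa u_0|\le C_\kappa\ep$, and $g=\kappa\ep$ outside $\Omega_0$. If $\kappa=\kappa(\ep)\to0$ slowly, these data satisfy Definition \ref{d.receding}. A convergent subsequence of solutions exists by \eqref{e.lip}.\qed

\subsection{Proof of Lemma \ref{l.clear}}\label{a.clear}

For solutions of \eqref{e.semi} we have $|\nabla\chi_\ep|\le2L\beta_\ep(u_\ep)=2L(\Delta-\partial_t)u_\ep$. In the limit,
\begin{equation}\label{e.perimeter}
\iint\phi\,|\nabla\chi|\le2L\iint u\,(\Delta\phi+\partial_t\phi)\qquad(0\le\phi\in C_c^\infty).
\end{equation}
Let $r_i:=\frac12+2^{-i-1}$ and $m_i:=\operatorname{ess\,sup}_{t>-r_i}\int_{B_{r_i}}\chi(\cdot,t)$. By monotonicity in time, $m_0\le\eta_0$. We take $\eta_0<\frac12|B_{1/2}|$. Then $u(\cdot,t)$ vanishes somewhere in $B_1$ for each $t>-1$, so $u\le2L\chi$ a.e.\ in $B_1\times(-1,\infty)$.

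In \eqref{e.perimeter}, take a cutoff supported in $B_{r_i}\times(-r_i,-r_{i+1})$ and equal to $1$ on $B_{r_{i+1}}$ during the middle third of this time interval. At these times $\int_{B_{r_{i+1}}}\chi\ge m_{i+1}$. The relative isoperimetric inequality gives
\[m_{i+1}^{(d-1)/d}\le C4^im_i.\]
If $\eta_0$ is small, this forces $m_i\to0$.\qed

\subsection{Proof of Proposition \ref{p.flat}}\label{a.flat}

\emph{Step 1: The free boundary condition.} Let $v$ be a non-degenerate limit pair and $X\in\Gamma(v)$. Let $\varphi$ be smooth with $\varphi(X)=0$ and $\nabla\varphi(X)\ne0$. Applying Lemma \ref{l.profile}(ii) to a tangent flow at $X$, we find
\begin{equation}\label{e.touch}
v\le\varphi_+\hbox{ near }X\ \Rightarrow\ |\nabla\varphi(X)|\geq1,\qquad v\ge\varphi_+\hbox{ near }X\ \Rightarrow\ |\nabla\varphi(X)|\le1.
\end{equation}

Say that $v$ is \emph{$\sigma$-flat} in direction $e$ on a set if $(x\cdot e-\sigma)_+\le v\le(x\cdot e+\sigma)_+$ there. For any $\sigma>0$, the pairs $u_j$ in the proposition are eventually $\sigma$-flat on $P_2$. This follows from uniform convergence and from Lemma \ref{l.clear}, applied on small cylinders in $\{x\cdot e<0\}$.

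\emph{Step 2: Improvement of flatness.} Fix $\alpha\in(0,1)$. We claim that there are $\rho,\sigma_0>0$ with the following property. If $0\in\Gamma(v)$ and $v$ is $\sigma$-flat on $P_1$ in direction $e_d$, with $\sigma\le\sigma_0$, then $v_{0,\rho}$ is $\rho^\alpha\sigma$-flat on $P_1$ in a direction $e$ with $|e-e_d|\le C\sigma$.

Take a sequence $v_j$ with flatness $\sigma_j\to0$. Define $w_j:=(v_j-x_d)/\sigma_j$ on $\mathcal K_j:=\overline{\{v_j>0\}}\cap P_1$. Then $|w_j|\le1$, and a subsequence converges locally uniformly in $P_1\cap\{x_d>0\}$ to a caloric function. Let $w^*$ and $w_*$ be the upper and lower half-relaxed limits of $w_j$ on $P_1\cap\{x_d\geq0\}$.

We use the following observation. Suppose that $\partial_d\varphi>0$ and $v_j\geq\varphi$ on $\mathcal K_j$ within a fixed cylinder centered on $\{x_d=0\}$. Then, for large $j$, $v_j\geq\varphi_+$ on the cylinder of half the size. Indeed, from a point where $\varphi>0$ we can move in direction $e_d$ into $\{x_d>\sigma_j\}\subset\{v_j>0\}$ without meeting $\Gamma(v_j)$.

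Suppose that $\psi$ is smooth and $w_*-\psi$ has a strict local minimum at $X\in\{x_d=0\}$, with $\partial_d\psi(X)>0$. Along a subsequence, $w_j-\psi$ attains its minimum $m_j$ over a fixed neighborhood at points $X_j\to X$. The function $\varphi:=x_d+\sigma_j(\psi+m_j)$ has $|\nabla\varphi(X_j)|>1$. By the observation and \eqref{e.touch}, $X_j\notin\Gamma(v_j)$. So $v_j$ is caloric near $X_j$, and $(\partial_t-\Delta)\psi(X)\geq0$. In the same way, $(\partial_t-\Delta)\psi(X)\le0$ at a strict local maximum of $w^*-\psi$ with $\partial_d\psi(X)<0$.

Extend $w^*$ and $w_*$ evenly in $x_d$. For $\theta>0$, the function $w^*+\theta|x_d|$ is a viscosity subsolution of the heat equation in $P_1$. To check this at a point of $\{x_d=0\}$, replace the test function by its even part and apply the previous paragraph. Likewise $w_*-\theta|x_d|$ is a supersolution.

Compare each of them with the caloric extension of its boundary values on $P_{3/4}$, and let $\theta\to0$. The boundary values of $w^*$ and $w_*$ agree outside $\{x_d=0\}$, a set of zero caloric measure. Hence $w^*=w_*=:w$ in $P_{3/4}$, and $w_j-w\to0$ uniformly on $\mathcal K_j\cap P_{1/2}$.

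The function $w$ is caloric and even, with $|w|\le1$ and $w(0)=0$. So $|w-p\cdot x|\le C\rho^2$ on $P_{2\rho}$ for some $p\perp e_d$ with $|p|\le C$. Let $e_j$ be the unit vector in the direction of $e_d+\sigma_jp$. For large $j$,
\[|v_j-x\cdot e_j|\le2C\rho^2\sigma_j\quad\hbox{on }\mathcal K_j\cap P_{2\rho}.\]
Choosing $\rho\le\frac14$ with $2C\rho\le\rho^\alpha$ and using the observation again proves the claim.

\emph{Step 3: Higher regularity.} Let $v$ be $\sigma$-flat on $P_2$ in direction $e_d$, with $\sigma$ small. Iterate Step 2 at every point of $\Gamma(v)\cap P_1$ and use interior estimates for the heat equation. This shows that, in $P_{3/4}$, $\Gamma(v)$ is a graph in direction $e_d$ of parabolic class $C^{1+\alpha}$, and $v$ is of the same class up to $\Gamma(v)$. Moreover $|\nabla v|=1$ on $\Gamma(v)$, and in $\{v>0\}$ we have $|\nabla v-e_d|\le C\sigma$ and $|D^2v|+|\partial_tv|\le Cv^{\alpha-1}$.

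The hodograph function $f$, defined by $v(y',f(y,t),t)=y_d$, solves a uniformly parabolic problem
\[\partial_tf=a_{il}(\nabla f)\partial_{il}f\ \hbox{ in }\{y_d>0\},\qquad\partial_df=\sqrt{1+|\nabla'f|^2}\ \hbox{ on }\{y_d=0\},\]
with smooth $a_{il}$. Take $q>d+2$ and $\alpha>1-1/q$, so that $f\in W^{2,1}_q$.

The tangential difference quotients of $f$ are bounded and solve linear oblique derivative problems. Their leading and boundary coefficients are bounded in $C^\alpha$, and their drifts are bounded in $L^q$. By the local $L^q$ estimates \cite[Chapter IV]{LSU}, $\nabla'f\in W^{2,1}_q\subset C^{1+\alpha'}$ for some $\alpha'>0$. The Neumann data of $f$ are therefore of class $C^{1+\alpha'}$, and Schauder theory gives $f\in C^{2+\alpha'}$. Differentiating the problem and repeating the Schauder estimates gives $f\in C^\infty$.\qed

\subsection{Proof of Lemma \ref{l.slab}}\label{a.slab}

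By Lemma \ref{l.profile}, the profile $U=U(s)$ is positive exactly on an interval $(a,b)$. There $U=sU'-2U''$, and differentiating gives $U''=-ce^{s^2/4}$ for a constant $c$. If $c=0$, then $(a,b)$ is a half-line with endpoint $0$, and the origin is regular. So $c\neq0$. Since $U$ is Lipschitz, the interval is bounded, and then $c>0$.

By uniqueness for the ODE, $U'\neq0$ at the endpoints. By \eqref{e.inner}, on each complementary half-space $\chi_v$ equals $1-|U'|^2$, evaluated at the adjacent endpoint. Hence $\chi_v=0$ there and $U'(a)=1=-U'(b)$. With $p:=1/(2c)$, these conditions read
\[a<0<b,\qquad\frac{e^{a^2/4}}{|a|}=\frac{e^{b^2/4}}b=p,\qquad\int_a^be^{s^2/4}ds=4p.\]
In particular $F(|a|)+F(b)=0$.

Suppose that $|a|\neq b$. Then these numbers are the two roots $s_-<\sqrt2<s_+$ of $e^{s^2/4}/s=p$. The logarithmic mean of $s_-^2$ and $s_+^2$ equals $2$, so $s_-^2+s_+^2>4$. Regarding $s_\pm$ as functions of $p$, we compute
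\[\frac d{dp}\big(F(s_-)+F(s_+)\big)=\frac4{2-s_-^2}-\frac4{s_+^2-2}>0.\]
Thus $F(s_-)+F(s_+)>2F(\sqrt2)>0$, a contradiction. Therefore $|a|=b=R_0$ and $U=\varsigma$. By monotonicity in time, $v$ and $\chi_v$ vanish for $t>0$.\qed

\end{document}
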